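\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}

\begin{document}
\title{A power saving for polynomial configurations in difference sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_1,\dots,P_\ell$ be integer polynomials of degree at most $k$ with no constant term. We show that if $A\subseteq[1,N]$ has more than $CN^{1-c/\ell}$ elements, where $c=c(k)>0$, then $A-A$ contains $\{P_1(d),\dots,P_\ell(d)\}$ for some $d\ne0$. This follows from a power saving for subsets of $\Z^k$ with no difference on the moment curve, which we prove using reflection positivity.
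\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Answering a question of Lov\'asz, Furstenberg \cite{F} and S\'ark\"ozy \cite{S} proved that a subset of $[1,N]$ with no nonzero square difference has density $o(1)$. S\'ark\"ozy's logarithmic bound was improved by Pintz, Steiger and Szemer\'edi \cite{PSS}, by Bloom and Maynard \cite{BM}, and by Green and Sawhney \cite{GS}, whose method was adapted to intersective polynomials in \cite{A}. A bound of the correct shape has recently been reached.

\begin{thmA}[OpenAI \cite{O1}]
There are absolute constants $c,C>0$ such that every $A\subseteq[1,N]$ with no nonzero square difference satisfies $|A|\le CN^{1-c}$.
\end{thmA}

The companion paper \cite{O2} does the same for any single intersective polynomial. Now fix $P_1,\dots,P_\ell\in\Z[d]$ of degree at most $k$, where $k\ge2$, with $P_i(0)=0$. That the difference set of a dense set contains all the values $P_i(d)$ for a common $d\neq0$ follows from the theorem of Bergelson and Leibman \cite{BL}. The strongest published bound that we know of for a general family is the following.

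\begin{thmB}[Lyall and Magyar \cite{LM}]
If $A\subseteq[1,N]$ and $\{P_1(d),\dots,P_\ell(d)\}\nsubseteq A-A$ for every $d\ne0$, then $|A|\le CN(\log\log N/\log N)^{1/\ell(k-1)}$, where $C=C(P_1,\dots,P_\ell)$.
\end{thmB}

Lyall and Magyar suggested that much better bounds should be attainable. We obtain a power saving for every family.

\subsection{Statement of main results}

\begin{thm}\label{main}
There is $c=c(k)>0$ such that if $A\subseteq[1,N]$ and $\{P_1(d),\dots,P_\ell(d)\}\nsubseteq A-A$ for every $d\ne0$, then
\[|A|\le CN^{1-c/\ell},\qquad C=C(P_1,\dots,P_\ell).\]
\end{thm}

As in \cite{LM}, a statement about sumsets follows.

\begin{cor}
If $A,A'\subseteq[1,N]$ and $A+A'$ contains no translate of $\{P_1(d),\dots,P_\ell(d)\}$ with $d\ne0$, then $|A||A'|\le 2CN^{2-c/\ell}$.
\end{cor}
\begin{proof}
For some $y$ the set $D=A'\cap(y-A)$ has at least $|A||A'|/2N$ elements, and $y+D-D\subseteq A+A'$.
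\end{proof}

We deduce Theorem \ref{main} from a result in $\Z^k$. Write $\gamma(d)=(d,d^2,\dots,d^k)$ and $Q_N=\Z^k\cap\prod_{i\le k}[0,N^i)$.

\begin{thm}\label{curve}
If $B\subseteq Q_N$ and $\gamma(d)\notin B-B$ for every $d\ge1$, then $|B|\le CN^{-c}|Q_N|$, where $c,C>0$ depend only on $k$.
\end{thm}

The greedy algorithm gives such sets of density $1/(2N)$, so the shape of this bound is correct. Our value of $c$ is very small.

The outer scheme of the proof is that of \cite{O1}. One applies a reflection positive multilinear form to a signed Fourier lift of the set, compares the result with its values on restrictions, and discards large denominators. The underlying Cauchy--Schwarz argument goes back to \cite{FILS}; see also \cite{CL}.

The local measures of \cite{O1} impose square differences along large complete bipartite graphs, which is possible because half of all residues are squares. The moment curve modulo $p$ is a Sidon set, so even $K_{2,2}$ is unavailable to us. We instead construct signed measures by perturbation in $\la\approx p^{-1/2}$. To be summable over the primes, the errors must be $O(\la^{2+c})$. In total variation they are far larger, and they become small only after further applications of Cauchy--Schwarz. The main new ingredient is a family of measures, indexed by a two-dimensional grid, which is closed under these applications.

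\emph{Notation.} We put $q\circ x=(qx_1,\dots,q^kx_k)$ and $e(t)=e^{2\pi it}$. Finite sets and compact groups carry their uniform probability measures, and $|\sigma|$ is the total variation norm of a measure $\sigma$. Constants $c,C>0$ may vary, and depend only on $k$ unless we say otherwise.

\section{Reduction to the key proposition}

\subsection{Proof that Theorem \ref{curve} implies Theorem \ref{main}}
This is the lifting argument of \cite{LM}. Let $\mathcal P:\Z^k\to\Z^\ell$ be the linear map with $\mathcal P\gamma(d)=(P_1(d),\dots,P_\ell(d))$, and let $N'=\lfloor N^{1/k}\rfloor$. Since $\mathcal Pb=O_{\mathcal P}(N)$ on $Q_{N'}$, averaging gives $y\in\Z^\ell$ for which $B=\{b\in Q_{N'}:\mathcal Pb+y\in A^\ell\}$ has density at least $c(\mathcal P)(|A|/N)^\ell$. This set has no difference $\gamma(d)$, so Theorem \ref{curve} applies. \qed

\subsection{Correlation along the curve}
Let $\Omega=[0,1)^k\times\widehat\Z^k$. A \emph{real cell of level $j$} is a box $2^{-j}\circ(x+[0,1)^k)\subseteq[0,1)^k$ with $x\in\Z^k$. A \emph{step function} on $\Omega$ depends only on the real cell of some fixed level and the residue class to some fixed modulus. We extend it by zero to $\R^k\times\widehat\Z^k$.

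A \emph{window of size $W$} is a pair of sets $E\subseteq\Omega$ and $E'\subseteq\R\times\widehat\Z$ of the following form. For some $j$ and $q$ with $2^j,q\le W$, the set $E$ is the product of a real cell of level $j$ and a class modulo $q$, and $E'$ is the product of $[0,2^{-j}]$ and a class modulo $q$. Put
\[I(F)=\int_E\int_{E'}F(x)F(x+\gamma(t))\,dt\,dx.\]

\begin{propn}\label{key}
There are $r$ and $C$, depending only on $k$, with the following property. If $F$ is a real step function with $\int F=\delta\in(0,1]$ and $\|F\|_r\le K$, where $K\ge2$, then $|I(F)|\ge(\delta/K)^C$ for some window of size $(K/\delta)^C$.
\end{propn}

\subsection{Proof that Proposition \ref{key} implies Theorem \ref{curve}}
Enlarging $N$ by a bounded factor, assume that $N=M^{C_1}$, where $M$ is a power of two and $C_1=C_1(k)$ is a large integer. Embed $Q_N$ in $\Omega$ by $n\mapsto(N^{-1}\circ n,n)$. Call the real cells of level $\log_2M$ \emph{blocks}. Over each block $R$ define
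\[F(x)=\sum_{\xi}\Bigl(\E_{n\in R}1_B(n)e(-\xi\cdot n)\Bigr)e(\xi\cdot x)\qquad(x\in\widehat\Z^k),\]
where $\xi$ runs over the points of $(\mathbb Q/\Z)^k$ with common denominator at most $M$. Then $F$ is a real step function with mean $\delta=|B|/|Q_N|$. The next lemma is proved in the Appendix.

\begin{lem}\label{lift}
\textup{(i)} We have $\|F\|_r\le C(k,r,\eta)M^\eta$ for all $r<\infty$ and $\eta>0$.

\textup{(ii)} If $B$ has no difference $\gamma(d)$ with $d\ge1$, then $|I(F)|\le CM^{-c}$ for every window of size $M^{1/2}$.
\end{lem}

If $\delta\ge M^{-\eta}$, with $\eta=\eta(k)$ small and $M$ large, this contradicts Proposition \ref{key} with $K=M^\eta$. \qed

\section{Setting the stage for the proof of Proposition \ref{key}}

Put $\e=10^{-2}$, $\rho=10^{-4}$ and $J=6k$. We shall choose, in this order, a large power of two $m$, large integers $p_0$ and $j_0$, a small $a>0$, and a large $r$. The number $m$ is absolute and the others depend only on $k$. Constants $C$ are independent of $p_0,j_0,a,r$, except in Step 4 of Section \ref{deduction}.

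\subsection{Places and restrictions}
The \emph{places} are the primes $p>p_0$, with $\Omega_p=\Z_p^k$ and $h_p=p$, and one further place $0$, with
\[\Omega_0=[0,1)^k\times\prod_{p\le p_0}\Z_p^k,\qquad h_0=2\prod_{p\le p_0}p.\]
Thus $\Omega=\prod_w\Omega_w$. Only finitely many places affect $F$, and we ignore the other primes.

A \emph{cell of level $j$} in $\Z_p^k$ is parametrized by $x\mapsto x_0+p^j\circ x$, with $x_0$ arbitrary. Real cells are parametrized similarly, and a cell of level $j$ in $\Omega_0$ is a product of cells of level $j$. Composing $F$ with such a parametrization, of level $j_w$ at each place $w$, gives a \emph{restriction} $G$ of \emph{height} $\prod h_w^{j_w}$. There are finitely many restrictions. We write $h(G)$ for the least height of $G$.

Let $T_w$ be the distribution of $(x,x+\gamma(t))$ on $\Omega_w^2$. Here $x$ and $t$ are uniform, except that their real components are uniform on $[0,1/2)^k$ and $[0,1/2]$. Let $T_w^j$ be the density obtained by averaging $T_w$ over pairs of cells of level $j$. Standard estimates, recalled in the Appendix, give the $L^2$ operator bounds
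\begin{equation}\label{gap}
\begin{gathered}
\|T_p^j-1\|_{\rm op}\le\la:=kp^{-1/2},\qquad \|T_p^j-T_p^{j-1}\|_{\rm op}\le Cp^{-j/k},\\
\|T_0^j-T_0^{j-1}\|_{\rm op}\le C(p_0)2^{-j/k}.
\end{gathered}
\end{equation}

\subsection{The grid}
Let $V=(\Z/m\Z)^2$, with directed edges
\[(i,j)\to(i+2(-1)^i,\,j+2(-1)^j).\]
Each vertex has two \emph{neighbours}, one along an incoming edge and one along an outgoing edge. We single out the edge from $v=(0,0)$ to $u=(2,2)$.

A \emph{line} is a vertical or horizontal line between two adjacent columns or rows. Together with the opposite line it divides $V$ into halves $V_1,V_2$. Reflection in the line preserves the directed edges, and we use it to identify the halves.

A \emph{law} at $w$ is a signed measure on $\Omega_w^V$. For a family $\nu=(\nu_w)$ of laws put
\[\Lambda_\nu\bigl((G_x)_{x\in V}\bigr)=\int\prod_{x\in V}G_x(z_x)\,d\textstyle\bigotimes_w\nu_w(z).\]
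The law at $0$ is uniform unless another is displayed. We regard $T_0$ and $T_0^j$ as laws by placing them on $(z_v,z_u)$.

Given a line, call $(\sigma,\sigma_1,\sigma_2)$ a \emph{triple} if
\[\sigma=\sum_i\phi_i\otimes\phi_i',\qquad\sigma_1=\sum_i\phi_i\otimes\phi_i,\qquad\sigma_2=\sum_i\phi'_i\otimes\phi'_i,\]
for measures $\phi_i,\phi_i'$ on one half. Equivalently, $\sigma_1$ and $\sigma_2$ are positive semidefinite forms and $\sigma(f,g)^2\le\sigma_1(f,f)\sigma_2(g,g)$. Sums of triples are triples, as are tensor products over places.

\subsection{Hubs}
Fix $p>p_0$. Let $X$ be the group of cells of level $J$ in $\Omega_p$, and let $\Delta=T_p^J-1$. The rows and columns of $\Delta$ have mean zero, $|\Delta(y,z)|\le\Delta(y,z)+2$, and $\|\Delta\|_{\rm op}\le\la$.

A \emph{pattern} $\tau$ labels some of the vertices as \emph{centres}, or as \emph{leaves} with a sign $\pm$. Each leaf is either \emph{plain} or \emph{marked}. Given $z\in X$, put the point mass $\delta_z$ at each centre, the density $\Delta(z,\cdot)$ at each positive leaf, and the density $\Delta(\cdot,z)$ at each negative leaf. Call the product measure $[\tau]_z$, and let $[\tau]=\E_z[\tau]_z$.

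Formal sums of measures on the sets $X^U$, $U\subseteq V$, form a commutative algebra. The product is the tensor product if the vertex sets are disjoint, and zero otherwise. Triples are preserved by this product too. An element of the algebra gives a law when all unspecified coordinates are made uniform.

If a line cuts $\tau$ into two nonempty halves, reflecting each half gives two symmetric patterns $\tau_1,\tau_2$, the \emph{doubles} of $\tau$. Let $\psi(\tau)$ be the sum of $\sin^{-2}(\pi\,{\rm dist}(x,y)/m)$ over the pairs $x,y$ in a common row or column with different labels, counting the absence of a label as a label. Normalize so that $0\le\psi\le1$. Then
\begin{equation}\label{psi}
\psi(\tau)>\tfrac12\bigl(\psi(\tau_1)+\psi(\tau_2)\bigr)\quad\text{unless $\tau$ is symmetric in the line.}
\end{equation}
Indeed, the difference is a sum of values of the quadratic form with kernel $\sin^{-2}(\vartheta+\vartheta')$, $0<\vartheta,\vartheta'<\pi/2$, at the differences between the indicators of a label on the two halves. With $y=\tan\vartheta$ and $y'=\tan\vartheta'$, this kernel equals $(1+y^2)(1+y'^2)\int_0^\infty te^{-t(y+y')}dt$. It is therefore positive definite.

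The \emph{hubs} are the following patterns, with the weights shown.
\begin{itemize}
\item \emph{Paths} (weight $1$): one centre with a plain leaf at its outgoing neighbour, or with plain leaves at both neighbours.
\item \emph{Dimers} ($\la^{1-2\e}$): two adjacent centres in a row. There is no leaf, or one plain leaf at a neighbour of a centre, or two such leaves which are mirror images in the line between the centres.
\item \emph{Bars} ($\la^{1+\e+\chi}$): at least two centres, all in one row.
\item \emph{Rectangles} ($\la^{2-8\e+\chi}$): four centres, in two adjacent columns and two rows.
\item \emph{Hooks} (the weight of the bar): a bar with one marked leaf. The leaf is at a neighbour of a centre, within the range of columns spanned by the bar.
\item \emph{Switched dimers} ($\la^{1-3\e}$): a second copy of each dimer with two leaves.
\item \emph{Fans} ($\la^{1+\e+\chi}$): centres in one row, and at least two leaves in one row at distance $2$ from it.
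\item \emph{Clouds} ($\la^{\e/2+\chi}$): no centres, and at least two leaves, which fill the product of a set of columns with one or two rows.
\end{itemize}
A leaf placed at a neighbour has the sign that produces the factor $\Delta$ of that directed edge. Fans and clouds have arbitrary signs and markings.

The \emph{size} $s(\tau)$ is the number of columns spanned by $\tau$. For rectangles and two-row clouds we add the distance between the rows. With $l(\tau)$ the number of leaves, the exponent $\chi$ above is
\[\chi(\tau)=\rho\,s(\tau)+\rho|V|^{-1}\bigl(\psi(\tau)-l(\tau)\bigr)\ge0.\]
We use only hubs of size at most $3/\rho$, and $m$ is much larger than this. Every hub other than a path is also included with rows and columns exchanged.

Next choose parameters $t_L\in[-1,1]$ for each line $L$, and $\theta_{x,\pm}\in[0,1]$ for each vertex $x$. Multiply the weight of a hub by $\theta_{x,\pm}$ for each marked leaf of sign $\pm$ at $x$. The last three types of hub are called \emph{switched}, and are also multiplied by \emph{gap factors} $1-\prod t_L$, as follows.
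\begin{itemize}
\item If the leaves lie in one row, there is one factor for each pair of consecutive leaves. The product is over the vertical lines between them.
\item A two-row cloud has just one factor. The product is over the horizontal lines between its rows.
\end{itemize}
Transposed hubs have the transposed factors. Let $\K$ be the sum of the measures $[\tau]$ over all hubs, with these coefficients. A hub with a leaf has mass zero, so the mass $Z\ge1$ of $\exp\K$ is independent of the parameters. Let $\M_p$ be the set of all the laws $Z^{-1}\exp\K$. Their total variations are $O(1)$.

\subsection{Approximate reflection positivity}
In the next lemma errors are measured in total variation.

\begin{lem}\label{closure}
\textup{(i)} For each $\nu\in\M_p$ and each line there is a triple
\[\bigl(\nu,\ \nu_1+O(\la^{2+\e}),\ \nu_2+O(\la^{2+\e})\bigr)\quad\text{with }\nu_1,\nu_2\in\M_p.\]
\textup{(ii)} There is a law $\mu_p$ of mass $1$, within $O(\la^{2+\e/2})$ of $\M_p$, such that $(\mu_p,\mu_p,\mu_p)$ is a triple for every line.
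\end{lem}

\begin{proof}
Fix a line $L$, and let $\K^\times$ be the part of $\K$ coming from hubs that meet both halves. For $i=1,2$, define $\K_i$ by reflecting the parameters of $V_i$ to the other half, keeping those of the lines perpendicular to $L$, and setting $t=-1$ on $L$ and the opposite line. We show that
\begin{equation}\label{triple}
(\K^\times,\K_1^\times,\K_2^\times)\text{ is a triple, up to }O(\la^{2+\e})\text{ multiples of symmetric patterns.}
\end{equation}

By symmetry it suffices to treat the untransposed hubs, for both directions of $L$, with the paths included when $L$ is vertical. We may adjoin the doubles of hubs that exceed the size limit, with coefficients given by the same formulae. We may also adjoin, with weight $\la^{2+\e}$, the double in a horizontal line of the set of centres of any fan or hook.

A hub with halves $\alpha,\beta$ equals $\E_z[\alpha]_z\otimes[\beta]_z$. Record its weight, times its gap factors for lines perpendicular to $L$, in the $(\alpha,\beta)$ entry of a symmetric matrix $A$ acting on $L^2(X)$-valued vectors. For a path, regard both ends of the cut edge as centres, and record the operator $\Delta$ or its transpose. Let $A'$ be the part of $A$ coming from switched hubs that are cut inside one of the gaps giving a factor.

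Let $\Theta_i$ be the diagonal matrix whose entry at $\alpha$, placed in $V_i$, is the product of its factors $\theta$ and its internal gap factors for lines parallel to $L$. Let $\Pi_i$ similarly record the product of the $t$'s of the parallel lines strictly between the cut and the nearest leaf. If $t$ denotes the parameter of the line at which a hub is cut, then $\K^\times$ has matrix
\[\Theta_1A\Theta_2-t\,\Theta_1\Pi_1A'\Pi_2\Theta_2,\]
while $\K_i^\times$ has matrix $\Theta_iA\Theta_i+\Theta_i\Pi_iA'\Pi_i\Theta_i$. So \eqref{triple} holds if $A$ and $A'$ are positive semidefinite.

Since $p_0$ is large, it is enough to show that each off-diagonal entry is $O(\la^c)$ times the geometric mean of the diagonal entries supplied by its doubles. The perpendicular gap factors do no harm. A two-row cloud cut vertically shares its factor with both doubles. In all other cases these factors are bounded and the doubles have none.

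Consider first a vertical cut of a bar, hook, fan or cloud, or a horizontal cut of a rectangle or cloud. Leaving out $\chi$, the exponents of the doubles are at most that of the hub. Both $s$ and $l$ equal their means over the doubles, so \eqref{psi} gives the required gain. For a hook we use that its $\chi$ is at most that of its bar.

The remaining asymmetric cuts are listed below, with $\chi$ left out and with $\|\Delta\|_{\rm op}\le\la$ counted for paths. Dimers include switched dimers.
\[\begin{array}{l|c|c}
\text{hub and cut}&\text{exponent}&\text{exponents of doubles}\\\hline
\text{path with one leaf}&1&1-2\e,\ 1+\e\\
\text{path with two leaves, cut next to the centre}&1&1-3\e,\ 1+\e\\
\text{path with two leaves, cut next to a leaf}&1&1+\e,\ 1-2\e\\
\text{dimer with one leaf, cut between the centres}&1-2\e&1-2\e,\ 1-3\e\\
\text{dimer, other vertical cut}&\ge1-3\e&1+\e,\ \e/2\\
\text{dimer, horizontal cut}&\ge1-3\e&2-8\e,\ \e/2\\
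\text{fan or hook, horizontal cut}&1+\e&2+\e,\ \e/2
\end{array}\]
In each case the exponent exceeds the mean for the doubles by at least $\e/4$, and restoring $\chi$ costs at most $10\rho$. The doubles of an entry of $A'$ also belong to $A'$. This proves \eqref{triple}.

A symmetric pattern is positive semidefinite, so the correction in \eqref{triple} can be moved to the second and third entries. Exponentiating, and multiplying by the exponentials of the hubs that lie in one half, proves (i).

For (ii), take all $t=-1$ and all $\theta=1$, so that $\K=\K_1=\K_2$ for every line. Add $\la^{2+\e/2}\sum_\tau\la^{\rho\psi(\tau)}[\tau]$ to $\K$, the sum being over all patterns. By \eqref{psi}, the crossing part of this sum is diagonally dominant for every line, and its diagonal absorbs the correction in \eqref{triple}. Exponentiate and normalize.
\end{proof}

\subsection{A seminorm}
For a family of laws $\nu$, put
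\[Y(\nu)=\max|\Lambda_\nu((G_x))|\prod_xh(G_x)^{-a},\]
the maximum being over all tuples of restrictions. Let $Y=Y(\mu)$, and let $Y^*$ be the supremum of $Y(\nu)$ over all choices of $\nu_p\in\M_p$.

If we translate each $G_x$ independently at random at a prime $p$, then any law of mass $1$ at $p$ acts on average like the uniform law. Translation preserves height. In particular $Y,Y^*\ge\delta^{|V|}$.

Let $S$ be a finite set of places. Let $\sigma$ be a measure on the cells of level $j_w$ occupied by some of the vertices, for $w\in S$; the level is $J$ unless stated otherwise. Form a family $\nu$ by using $\sigma$ at $S$, with the remaining vertices placed in fixed cells there, and using laws from $\M_p$ at the other primes. Define
\[\|\sigma\|=\sup_\nu\frac{Y(\nu)}{Y^*\prod_{w\in S}h_w^{aj_w|V|}},\]
the supremum being over all these choices. Placing a vertex in a cell amounts to restricting its function and averaging. The remark on translations therefore gives
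\begin{equation}\label{N1}
\|\sigma\|\le|\sigma|,\qquad\|\sigma\otimes\sigma'\|\le\|\sigma\|\,|\sigma'|,
\end{equation}
for $\sigma'$ on other vertices or at other places.

We take $aJ|V|\le\e/100$ and put $\kappa=\sum_{p>p_0}p^{-1-\e/10}$. Then
\[\sum_{p>p_0}\la^{2+\e/4}p^{aJ|V|}\le C\kappa,\]
and $\kappa\to0$ as $p_0\to\infty$. Apply Lemma \ref{closure}(i) at every prime outside $S$, expand the product of the errors, and use \eqref{N1}. This shows that
\begin{equation}\label{N2}
\|\sigma\|\le2\|\sigma_1\|^{1/2}\|\sigma_2\|^{1/2}\quad\text{for every triple }(\sigma,\sigma_1,\sigma_2).
\end{equation}

\section{The proof of Proposition \ref{key}}

We need three lemmas. The first says that the choice of law in $\M_p$ hardly matters.

\begin{lem}\label{L1}
If $\nu,\nu'\in\M_p$, then $\|\nu-\nu'\|\le C\la^{2+\e/4}$.
\end{lem}

The second places the pair $(z_v,z_u)$ exactly on the curve.

\begin{lem}\label{L2}
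There are $\nu_p^*\in\M_p$ and laws $\nu_p^\circ=T_p(z_v,z_u)\pi_p$, with $\pi_p$ a measure on $X^V$, such that the following hold. The $(v,u)$-marginal of $\pi_p$ is a constant $1+O(\la^{2+\e})$, and that of its absolute value is $O(1)$. For all restrictions $G_x$,
\[|\Lambda_{T_0,\nu^\circ}((G_x))-\Lambda_{T_0^{j_0},\nu^*}((G_x))|\le C\kappa Y^*\prod_xh(G_x)^a.\]
\end{lem}

The third is an analogue of the conductor decay in \cite{O1}. Write $G=\sum_SG_S$, where $G_S$ is the part of $G$ whose frequencies involve exactly the set $S$ of primes greater than $p_0$. Put $q_S=\prod_{p\in S}p$ and $G^{[\zeta]}=\sum_Sq_S^\zeta G_S$.

\begin{lem}\label{L3}
There is $b>0$ such that, for $\Lambda=\Lambda_\mu$ or $\Lambda=\Lambda_{T_0,\nu^\circ}$,
\[|\Lambda((G_x^{[\zeta_x]}))|\le C\prod_x\|G_x\|_{|V|}\quad\text{whenever all }\operatorname{Re}\zeta_x\le b.\]
\end{lem}

\subsection{Deduction of the proposition}\label{deduction}

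\emph{Step 1.} Use Lemma \ref{closure}(ii) and \eqref{N1} to pass from $\mu$ to laws in $\M_p$. Then change these laws one prime at a time, using Lemma \ref{L1}. For any $\nu_p\in\M_p$ we get
\begin{equation}\label{tele}
|\Lambda_\mu((G_x))-\Lambda_\nu((G_x))|\le C\kappa Y^*\prod_xh(G_x)^a.
\end{equation}
In particular $Y^*\le2Y$.

\emph{Step 2.} Take a tuple attaining $Y$. By Lemma \ref{closure}(ii) and Cauchy--Schwarz, the tuples obtained by reflecting either half in any line also attain $Y$. Reflection doubles a rectangle of vertices on which the tuple is constant. Hence $Y$ is attained by a constant tuple $(G,\dots,G)$. Put $h=h(G)$, and write $\Lambda(G)$ for $\Lambda(G,\dots,G)$. Then
\[Y':=\Lambda_\mu(G)=Yh^{a|V|}\ge(\delta h^a)^{|V|}.\]

\emph{Step 3.} Let $\beta=1/\max T_0^{j_0}$. Split the uniform measure for $(z_v,z_u)$ at the place $0$ as $\beta T_0^{j_0}+(1-\beta T_0^{j_0})$. The second part is nonnegative and has mass $1-\beta$, so by maximality it contributes at most $(1-\beta)h_0^{2aj_0}Y'$. As $a$ is small, $\Lambda_{T_0^{j_0},\mu}(G)\ge Y'/2$.

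This quantity is an average of values of $\Lambda_\mu$ at tuples whose heights have product at most $h_0^{2j_0}h^{|V|}$. So \eqref{tele} and Lemma \ref{L2} give
\begin{equation}\label{big}
\Lambda_{T_0,\nu^\circ}(G)\ge Y'/2-C\kappa Y'\ge\delta^{|V|}/4.
\end{equation}

\emph{Step 4.} Choose $r\ge\max(|V|,2k^2/a)$. The cell defining $G$ has measure at least $h^{-k^2}$, so $\|G\|_{|V|}\le Kh^{a/2}$. Lemma \ref{L3} gives $Y'\le C(Kh^{a/2})^{|V|}$. Hence $h$ and $\|G\|_{|V|}$ are at most $(K/\delta)^C$.

At each vertex other than $v,u$, replace $G$ by
\[G^\flat=\sum_S\bigl(1-\min\{1,(q_S/W)^{2b}\}\bigr)G_S.\]
We have $\min(1,y^{2b})=\frac1\pi\int_\R y^{b+it}\frac{b\,dt}{b^2+t^2}$. So Lemma \ref{L3} bounds the resulting change in \eqref{big} by $CW^{-b}\|G\|_{|V|}^{|V|}$. This is at most $\delta^{|V|}/8$ for a suitable $W=(K/\delta)^C$.

At these vertices $G^\flat$ is averaged over $\Omega_0$ and over cells of level $J$. It thus becomes a combination of at most $W^C$ characters of order at most $W^C$, with coefficients at most $\|G\|_{|V|}$. Select one character for each vertex by the pigeonhole principle, and integrate out these vertices. By the statement about marginals in Lemma \ref{L2}, we obtain
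\[\Bigl|\int G(x)G(y)\,\Xi(x,y)\,d\textstyle\bigotimes_wT_w(x,y)\Bigr|\ge(\delta/K)^C,\]
where $|\Xi|\le1$ and $\Xi$ is periodic with period at most $(K/\delta)^C$.

Finally undo the parametrization defining $G$. Since $q\circ\gamma(t)=\gamma(qt)$, the last integral is a combination of at most $(K/\delta)^C$ integrals $I(F)$. The sizes of the windows and the coefficients are also at most $(K/\delta)^C$. The proposition follows. \qed

\subsection{Chains}
A \emph{horizontal chain} at a place is a measure built as follows. Some vertical lines divide a strip into zones.
\begin{itemize}
\item Each zone carries a \emph{node}. This is a finite signed measure space, with maps giving the cells of some of the vertices in the zone. It has two further cell-valued maps, its input and its output. Their distributions under the absolute value of the measure are at most $C$ times uniform.
\item Each dividing line carries a \emph{link}. This is a kernel evaluated at the output on its left and the input on its right. Its rows and columns have $L^1$ norm at most $C$, and its operator norm is at most a specified number $\la_i\le1$.
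\end{itemize}
The chain is the product of the nodes and links, pushed forward to the vertices. If the strip has bounded width, its total variation is $O(1)$. Vertical chains are defined in the same way.

\begin{claim}\label{chain}
Let $\sigma$ be a tensor product of $n\ge1$ horizontal chains, at the same or different places, in a strip of width $s$. Let $\Gamma$ be the product of all the $\la_i$. If $\eta>0$ and $m\ge m_0(s,\eta)$, then $\|\sigma\|\le C(k,s,\eta)^n\,\Gamma^{1-\eta}$.
\end{claim}

\begin{proof}
Cut along a vertical line. A chain with a link $\Delta_i$ on that line has the form $\E_{y,y'}\Delta_i(y,y')\phi_y\otimes\phi'_{y'}$. It forms a triple with $\la_i\E_y\phi_y\otimes\phi_y$ and $\la_i\E_y\phi'_y\otimes\phi'_y$. Any other chain has the form $\int\phi_\omega\otimes\phi'_\omega\,d\omega$, integrated over the node whose zone is cut. It forms a triple with $\int\phi_\omega\otimes\phi_\omega\,|d\omega|$ and $\int\phi'_\omega\otimes\phi'_\omega\,|d\omega|$.

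Apart from the scalars $\la_i$, the new measures are chains of at most twice the width, with larger constants. Their links are those on one side of the line, together with their mirror images. Let $\sigma_1,\sigma_2$ be the two resulting tensor products, and put $D(\sigma)=\|\sigma\|/\Gamma$. By \eqref{N2},
\[D(\sigma)\le2D(\sigma_1)^{1/2}D(\sigma_2)^{1/2},\qquad\text{and also}\qquad\Gamma_1\Gamma_2\ge\Gamma^2.\]

We induct on the number $g$ of lines carrying links, for all $s$ and $\eta$ at once. The case $g=0$ is \eqref{N1}. If $g$ is odd, cut along the middle one; both $\sigma_i$ then have $g-1$ such lines. If $g$ is even, cut along one of the two middle lines. Then $\sigma_1$ has $g-2$ such lines and $\sigma_2$ has $g$, and we can choose the line so that $\Gamma_2\ge\Gamma$. The inductive hypothesis gives $D(\sigma)\le C^n\Gamma^{-\eta/4}D(\sigma_2)^{1/2}$. Iterate this $j$ times, and finish with the trivial bound $D\le C^n/\Gamma$. We obtain $D(\sigma)\le C^n\Gamma^{-\eta/2-2^{-j}}$.

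Only boundedly many cuts are made. So for large $m$ all the strips remain narrower than $m/2$, and the opposite lines play no part.
\end{proof}

For the rest of this section $\eta=\e/10$.

\subsection{Proof of Lemma \ref{L1}}

\begin{claim}\label{cloud}
If $\tau$ is a cloud pattern of width at most $s$ and $m\ge m_0(s)$, then $\|[\tau]\|\le C(k,s)\la^{2-\eta}$.
\end{claim}

\begin{proof}
We prove the bound $C\la^{2-2^{1-i}}$ by induction on $i$, for all $s$ at once. The case $i=0$ is trivial.

If $\tau$ has one row, cut off its leftmost leaf. As in the proof of Claim \ref{chain}, we get $\|[\tau]\|\le C\la\|[\tau']\|^{1/2}$, where $\tau'$ is a cloud at most twice as wide. This gives the inductive step.

If $\tau$ has two rows, we induct also on the number of columns that it occupies. For one column, $[\tau]$ is a kernel of norm at most $\la^2$ joining two vertices, and \eqref{N2} gives the bound $C\la^2$.

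In general, \eqref{N2} allows us to assume that $\tau$ is symmetric in a horizontal line. Then $[\tau]=\E_z\phi_z\otimes\phi_z$. Separating the leftmost leaf, write $\phi_z=\E_y\Delta(z,y)\delta_y\otimes\phi'_z$; a negative leaf is treated in the same way. By Cauchy--Schwarz in $y$, the form $[\tau]$ is dominated in the positive semidefinite order by
\[\sigma'=2\,\E_{z,y}\bigl(\Delta(z,y)+2\bigr)(\delta_y\otimes\phi_z')\otimes(\delta_y\otimes\phi'_z).\]
Thus $([\tau],\sigma',\sigma')$ is a triple.

The constant $2$ contributes a cloud with fewer columns, times a bounded measure. In the other term, $\Delta(z,y)$ is a link joining the leftmost column to the rest. Cutting there bounds this term by $C\la\|[\tau']\|^{1/2}$, with $\tau'$ a cloud at most twice as wide. This completes the induction.
\end{proof}

The difference $\exp\K-\exp\K'$ is $\K-\K'$ times an element of bounded total variation. Only switched hubs and hooks occur in $\K-\K'$. So by \eqref{N1} it suffices to bound the weight times $\|[\tau]\|$ for each of them.

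For a cloud, Claim \ref{cloud} gives $C\la^{\e/2+2-\eta}$. For a fan or a hook, apply \eqref{N2} with a line between the centres and the leaves. One double has total variation $1$ and the other is a cloud, so the bound is $C\la^{1+\e}\la^{1-\eta/2}$. A switched dimer is a chain with two links, so Claim \ref{chain} gives $C\la^{1-3\e}\la^{2-2\eta}$. Each of these is $O(\la^{2+\e/4})$. \qed

\subsection{Proof of Lemma \ref{L2}}
Define $\nu_p^*$ by taking all $t_L=1$, taking $\theta_{u,+}=\theta_{v,-}=1$, and setting the other $\theta$'s to zero. All switched hubs vanish, and the only surviving hooks are those whose leaf is attached along the edge $v\to u$. In this proof hubs carry their weights.

Let $H$ be a surviving hub containing $v$ but not $u$, or else the \emph{trivial} hub, which is the uniform measure at $v$. Let $H'$ be a disjoint hub of the same kind for $u$. Let $\mathcal R$ be the exponential of the sum of the surviving hubs disjoint from both.

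The surviving hubs containing both $v$ and $u$ are exactly the products $\Delta(z_v,z_u)HH'$ in which one of $H,H'$ is trivial and the other is one of the following:
\begin{itemize}
\item trivial, or a single edge, or a dimer without leaves;
\item a dimer whose only leaf is the mirror image of the other endpoint of $v\to u$;
\item a bar whose range includes that other endpoint.
\end{itemize}
Call these pairs \emph{complete}. Then
\[Z\nu_p^*=\sum_{H,H'}HH'\mathcal R+\sum_{\text{complete}}\Delta(z_v,z_u)HH'\mathcal R.\]

Suppose that a measure with coefficient $O(\la^e)$ can be read as a product of horizontal chains with $g_1$ links $\Delta$, and also as a product of vertical chains with $g_2$ such links. We then assign it the \emph{value} $e+(g_1+g_2)/2$. We give the hubs the following values, ignoring $\chi\ge0$.
\[\begin{array}{c|c|c|c|c|c|c}
\text{trivial}&\text{edge}&\text{two edges}&\text{leafless dimer}&\text{other dimer}&\text{bar}&\text{rectangle}\\\hline
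0&1&2&1-2\e&2-2\e&1+\e&2-8\e
\end{array}\]
\emph{Retain} a pair if its two values have sum at most $2$. Every complete pair is retained, and every discarded pair has value at least $2+\e$. Put
\[\pi_p=Z^{-1}\sum_{\text{retained}}HH'\mathcal R.\]
The measures $H$ and $H'$ are independent, and each is translation invariant. A discarded pair has mass zero unless it has no leaves, in which case its mass is $O(\la^{2+\e})$. This proves the assertions about marginals.

\begin{claim}\label{cases}
For every retained pair, some line separates $H$ from $H'$. If the pair is not complete, then $\Delta(z_v,z_u)HH'$ has value at least $2+\e$.
\end{claim}

\begin{proof}
We may transpose the grid, and exchange $v$ with $u$ by the reflection in the point $(1,1)$. The first assertion is immediate for complete pairs. The other retained pairs are as follows.

(a) The product is a path with three edges. Its value is $3$.

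(b) $H$ is a leafless dimer and $H'$ is an edge. There are two links in each direction, so the value is $3-2\e$.

(c) $H$ is a leafless dimer, and $H'$ is a leafless dimer or a bar lying in row $2$. Since $H$ lies below that row, $v\to u$ is a link. The value is at least $5/2-4\e$.

In the remaining cases $H'$ is trivial and $H$ is untransposed.

(d) $H$ is a bar whose range does not include column $2$. Then $v\to u$ is a link in both directions, and the value is $2+\e$.

(e) $H$ is a rectangle. It lies to the left of column $2$, so the value is at least $5/2-8\e$.

(f) $H$ is a dimer with leaves. Either $v$ is a leaf, or $v$ is a centre and the leaves are in row $-2$. In both cases $H$ lies in rows at most $0$, so $v\to u$ is a link of a vertical chain.
\begin{itemize}
\item If $v$ is a leaf, there is a horizontal chain with two links, namely the two edges at $v$.
\item If $v$ is a centre and $H$ has one leaf, that leaf gives a second link in the vertical chain. The rightmost vertex of the product is a leaf, and gives a link in a horizontal chain.
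\item If $v$ is a centre and $H$ has two leaves, the leftmost and rightmost vertices of the product give two links in a horizontal chain.
\end{itemize}
Thus $g_1+g_2\ge3$, and the value is at least $5/2-2\e$.
\end{proof}

Now write $T_p=1+\Delta+\sum_{j>J}(T_p^j-T_p^{j-1})$; only finitely many terms affect step functions. Then $\nu_p^\circ-\nu_p^*$ is a sum of terms of two kinds, each multiplied by a bounded measure $Z^{-1}\mathcal R$.
\begin{itemize}
\item There are $O(1)$ terms of value at least $2+\e$, each with $g_1+g_2\le8$. They come from the discarded pairs and from Claim \ref{cases}.
\item For each $j>J$ there are $O(1)$ terms $(T_p^j-T_p^{j-1})HH'$. By Claim \ref{cases} and \eqref{gap}, each has a link of norm at most $Cp^{-j/k}$ in at least one direction.
\end{itemize}
At the place $0$ write $T_0=T_0^{j_0}+\sum_{j>j_0}(T_0^j-T_0^{j-1})$. Each term of the last sum is a link in both directions.

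Expand the tensor product over all places. Apply Claim \ref{chain} to each resulting term, once horizontally and once vertically, and take the geometric mean. The bound is a product over the places at which an error was selected. After including the powers of $h_w$ in the definition of $\|\cdot\|$, the errors at $p$ have total weight at most
\[C\la^{2+\e-4\eta}p^{aJ|V|}+C\sum_{j>J}p^{-j/3k+aj|V|}\le Cp^{-1-\e/10}.\]
The errors at $0$ have total weight at most
\[C(p_0)\sum_{j>j_0}2^{-j/2k}h_0^{aj|V|}\le\kappa,\]
because $j_0$ is large and $a$ is small. By \eqref{N1}, the probability measure $T_0^{j_0}$ costs a factor $h_0^{aj_0|V|}\le2$. Summing over the nonempty sets of errors gives $O(\kappa)$, as required. \qed

\subsection{Proof of Lemma \ref{L3}}
Let $n=|V|$, and let $\nu$ be $\mu_p$ or $\nu_p^\circ$. Expand $\nu$ into products of hubs, writing $T_p=1+(T_p-1)$. Each nonconstant term is translation invariant. We claim that its action on functions $g_x$ has the form
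\[\E_\omega\,w(\omega)\prod_x(k_xg_x)(\omega),\qquad|w|\le Cp^{-b'},\]
where $b'>0$ is absolute and the operators $k_x$ have norm $O(1)$ on $L^2$, $L^n$ and $L^\infty$, apart from one operator which may instead annihilate constants and be bounded on $L^2$ and $L^n$ only.

If the term has a coefficient $O(\la^{\e/2})$, let $\omega$ be the whole tuple, distributed according to the normalized absolute value of the term. Otherwise the term is a disjoint union of paths. In that case leave one end vertex out of $\omega$, and use that $\Delta$ and $T_p-1$ have norm $O(\la^{2/n})$ on $L^n$, by interpolation. This proves the claim.

Write $g_x=\E g_x+g_x'$. Then $\nu/\nu(1)$ is $\prod_x\E g_x$ plus a bounded number $D$ of terms
\[\E_\omega\,w_i(\omega)\prod_{x\in U_i}(k_xg'_x)(\omega)\prod_{x\notin U_i}\E g_x,\qquad|w_i|\le Cp^{-b'}.\]
By translation invariance we may assume that $|U_i|\ge2$. Put $b=b'/4n$. With $i$ uniform and $s_x$ independent random signs, $\nu/\nu(1)$ equals
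\[\E\Bigl(1+Dp^{2b|U_i|}w_i\prod_{x\in U_i}s_x\Bigr)\prod_x\bigl(\E g_x+1_{U_i}(x)\,s_xp^{-2b}k_xg_x'\bigr).\]
The first factor is a probability density. Since $|U_i|\ge2$, it does not change the distribution of any $(i,\omega,s_x)$.

By Taylor's formula, $\E|y+s_xf|^n-|y|^n\le C(|y|^{n-2}\|f\|_2^2+\|f\|_n^n)$ for a constant $y$. Similarly, $\E|y+f|^n-|y|^n\ge c(|y|^{n-2}\|f\|_2^2+\|f\|_n^n)$ when $\E f=0$. As $p$ is large, each map
\[g\mapsto\E g+1_{U_i}(x)\,s_xp^{\zeta-2b}k_xg',\qquad\operatorname{Re}\zeta\le b,\]
is therefore a contraction on $L^n$. So is the tensor product of these maps over the primes. The marginals of $T_0$ are bounded, and $\prod_p\nu_p(1)=O(1)$. H\"older's inequality finishes the proof. \qed

\appendix
\section{Analytic estimates}

\subsection{Exponential sums}
Let $S(\xi)=\E_{t\in\Z_p}e(\xi\cdot\gamma(t))$, where $\xi$ has exact denominator $p^n$ with $n\ge1$. Hua's estimate \cite{V} states that $|S(\xi)|\le Cp^{-n/k}$. For $p>k$ and $n=1$, Weil's bound \cite{IK} gives $|S(\xi)|\le(k-1)p^{-1/2}$. For $p>k$ and $n\ge2$, summing over the top digit of $t$ confines $t$ to at most $k-1$ classes modulo $p$, so $|S(\xi)|\le(k-1)/p$. These give the first two bounds in \eqref{gap}.

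Van der Corput's lemma \cite{St} gives $|\int_0^{1/2}e(\xi\cdot\gamma(t))dt|\le C(1+|\xi|)^{-1/k}$ for $\xi\in\R^k$. Hence the convolution of $f$ with this curve is within $C2^{-j/k}\|f\|_2$, in $L^2$, of its averages over real cells of level $j$. Combining this with Hua's estimate at the primes $p\le p_0$ gives the third bound in \eqref{gap}.

We also use the following form of Weyl's inequality \cite[Appendix A]{LM}. If $L\ge\eta^{-C}$ and $|\sum_{d\le L}e(\alpha\cdot\gamma(d))|>C\eta L$, then there are $q\le\eta^{-k}$ and integers $a_i$ with
\begin{equation}\label{weyl}
|\alpha_i-a_i/q|\le\eta^{-k}L^{-i}\qquad(1\le i\le k).
\end{equation}

\subsection{Proof of Lemma \ref{lift}(i)}
Similar estimates appear in \cite{GS,O1}. The inequality \eqref{ros} below is of the kind used in \cite{KLLM}.

Work over a single block, and take $r\ge4$ even. Let $g=y+g'$ be a function with values in a Hilbert space, where $y$ is constant and $\E g'=0$. For small $\beta=\beta(r)$, Taylor's formula gives
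\[\E|y+\beta g'|^r\le\|g\|_2^r+\|g'\|_r^r.\]
Apply this one prime at a time, to the function obtained from $F$ by multiplying each frequency by $\beta^{-1}$ for every prime in its denominator. We obtain
\begin{equation}\label{ros}
\|F\|_r^r\le\beta^{-rg}\sum_S\E_{x_S}\|L_SF(x_S,\cdot)\|_2^r.
\end{equation}
Here $S$ runs over all sets of primes, $L_SF$ consists of the frequencies whose denominator is divisible by every prime in $S$, and $g=o(\log M)$ bounds the number of prime factors of a denominator.

Split $L_SF$ according to the part $q$ of the denominator composed of primes in $S$. There are $M^{o(1)}$ possible $q\le M$. The sum of $e(\xi\cdot(x-n))$ over the $\xi$ of exact denominator $q$ is a signed sum of $2^{|S|}$ terms $q'^k1_{n\equiv x\,(q')}$, with $q'\mid q$.

On each of these residue classes within the block, distinct characters with denominators at most $M$ and coprime to $q$ have inner product $O(M^4/N)$. Bessel's inequality therefore gives $\|L_SF(x_S,\cdot)\|_2\le M^{o(1)}$, uniformly in $S$ and $x_S$. Also $\sum_S\|L_SF\|_2^2\le2^g\|F\|_2^2\le C2^g$. Inserting these bounds in \eqref{ros} gives the result. \qed

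\subsection{Proof of Lemma \ref{lift}(ii)}
Let $f=1_B$, and let $f^\sharp(n)=F(N^{-1}\circ n,n)$. Put
\[I(g,g')=\frac1{N|Q_N|}\sum g(n)g'(n+\gamma(d)),\]
the sum being over $n\in E$ and $d\ge1$ with $(d/N,d)\in E'$. By hypothesis $I(f,f)=0$.

We have $I(f^\sharp,f^\sharp)=I(F)+O(M^C/N)$. To see this, expand $F$ into characters on blocks, which gives at most $M^C$ terms. Each term sums a function of period at most $M^3$ over a region with Lipschitz boundary, and may be replaced by its volume times its mean.

On each block, near orthogonality of the characters gives $\E|f^\sharp|^2\le C$, and also $|\E(f-f^\sharp)(n)e(-\xi\cdot n)|\le1/M$ for every $\xi$ of denominator at most $M$. Write
\[I(f,f)-I(f^\sharp,f^\sharp)=I(f-f^\sharp,f)+I(f^\sharp,f-f^\sharp).\]
Detect the congruences defining $E$ and $E'$ by averages of characters, and express each term as an integral over $\alpha\in(\R/\Z)^k$. Let $\eta=M^{-1/12k^2}$.

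The $\alpha$ at which the sum over $d$ is at most $C\eta N$ contribute $O(\eta)$, by Plancherel's identity. By \eqref{weyl}, the remaining $\alpha$ lie in at most $C\eta^{-k(k+1)}$ boxes with sides $O(\eta^{-2k}N^{-i})$. Even after the shifts caused by the congruences, the centres of these boxes have denominators at most $M$.

The offset from the centre changes the phase by $O(\eta^{-2k}/M)$ across a block. So on these boxes the Fourier transform of $f-f^\sharp$, restricted to any union of blocks, is $O(\eta^{-2k}M^{-1}|Q_N|)$. The other Fourier transform is $O(|Q_N|)$. These boxes therefore contribute $O(\eta^{-6k^2}/M)=O(M^{-1/2})$. \qed

\end{document}
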